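\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Ising Model with Random Layers: Analysis of the McCoy--Wu Transition Through Random Riccati Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the quenched free energy of the square-lattice Ising ferromagnet whose couplings are constant along each row and i.i.d.\ from row to row. In 1968, McCoy and Wu predicted from a weak disorder approximation that such disorder replaces Onsager's logarithmic singularity by one at which the free energy is infinitely differentiable but not analytic. Each Fourier mode of the model is written as a scalar random Riccati equation (RRE), and the influence of distant rows is controlled through the strings of Riccati maps that fail to erase their initial condition. It is shown that the free energy is infinitely differentiable at every temperature, the critical one included, for nondegenerate disorder of any strength under mild moment conditions. This covers the original model of McCoy and Wu, as well as two-valued disorder. Further, for a class of laws containing all independent Gamma-distributed horizontal and vertical couplings, it is proved that the free energy is analytic except at the critical temperature, where its Taylor series diverges. For these laws the prediction therefore holds in full, with no approximation of the lattice model.
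\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

For the homogeneous Ising model on the square lattice, the specific heat diverges logarithmically at the critical temperature \cite{Onsager}. A basic question about disordered systems is whether such a singularity survives the addition of quenched randomness \cite{Harris}. The classical test case is the model of McCoy and Wu \cite{MW}, in which the couplings vary randomly in one lattice direction only. For a particular narrow distribution, and to leading order in its width, they found that the divergence disappears: the free energy is infinitely differentiable at the critical temperature, although it is not analytic there.

This paper studies that prediction for the lattice model itself. In the physics literature, the model is analyzed further in \cite{SM}, special solvable laws are treated in \cite{NO}, and the associated quantum chain is described by a renormalization argument in \cite{Fisher,FY}. The mathematical work starts from an exact formula, which expresses the free energy as the integral, over a Fourier variable $\theta$, of the Lyapunov exponent of a product of random $2\times2$ matrices. For fixed $\theta>0$ and bounded disorder this exponent is analytic in the temperature by \cite{Ruelle}, so the difficulty lies in the limit $\theta\to0$. In \cite{DH}, a power law is predicted for that limit away from criticality. It is proved for a range of exponents in \cite{GGG}, and the regular terms that precede it are obtained in \cite{Havret}. In \cite{GG}, sharp asymptotics of the Lyapunov exponent are established exactly at criticality, and the assumptions on the disorder are weakened in \cite{CGGH}. These results concern a fixed temperature, and they give no control of temperature derivatives. The work closest to ours is \cite{CGG}. There, the approximation of McCoy and Wu is identified as a diffusion limit, and the \emph{approximate} free energy is proved to be smooth and not analytic. To the best of our knowledge, neither property has been proved for the free energy of the lattice model.

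In contrast, we make no approximation and do not assume weak disorder. Our starting point is the analysis of gossip Kalman filtering by Li, Kar, Moura, Poor, and Cui \cite{LKMPC}, which builds on \cite{KM}. In that analysis, an order-preserving RRE is described by strings of Riccati maps. Certain strings erase the initial condition uniformly, so the invariant measure is governed by finite strings, and the probability of a rare event is governed by the cheapest strings that produce it. Each Fourier mode of the Ising model is an RRE of this kind. No fixed string erases its initial condition uniformly in $\theta$, but we show that a string of length about $\ln^2(1/\theta)$ does so with probability bounded below. Memory over $n$ rows is then a rare event, with a cost of order at least $n^{1/3}$. This outweighs every temperature derivative and proves smoothness. Averaged decay estimates have been used to prove smoothness before, in the high-temperature Griffiths regime \cite{DKP}; here they apply at the critical point.

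After establishing smoothness, we determine the invariant measure of the RRE for small $\theta$ and for complex temperatures near the critical one. The measure is obtained by matching two boundary layers. This idea is due to \cite{DH} and is made rigorous at a fixed real temperature in \cite{GGG,GG}. We carry out the matching almost up to the first complex singularity, which is what is needed to show that the Taylor series of the free energy diverges.

Section~\ref{sec:model} introduces the model, the assumptions, and the Riccati representation. Section~\ref{sec:main} states the main results. Section~\ref{sec:strings} estimates the memory of strings, and Section~\ref{sec:inv} analyzes the invariant measures. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:concl} concludes.

\subsection{Notation and Preliminaries}

The letters $C$ and $c$ denote positive constants that may change from line to line. For functions on $(0,\infty)$ we write $(p*g)(x)=\int_0^xp(x-y)g(y)\,dy$. For $i\in\{1,2\}$ we put $i'=3-i$. We also put $e_\alpha(x)=(e^{\alpha x}-1)/\alpha$, with $e_0(x)=x$. The main symbols are listed in Table~\ref{tab}.

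\textbf{Function spaces:} $\mathcal C$ is the space of continuous complex functions on $[0,\infty]$ with the supremum norm $\|\cdot\|$. For real $\rho$, $X_\rho$ is the space of continuous complex functions on $[0,\infty)$ with $e^{-\rho x}g(x)\to0$ as $x\to\infty$, with norm $\|g\|_\rho=\sup_xe^{-\rho x}|g(x)|$.

\textbf{Wiener--Hopf operators:} We use the following theorem of Krein \cite{Krein}. Let $h\in L^1(\mathbb R)$, and suppose that the symbol $1-\int e^{\mathrm iyx}h(x)\,dx$ does not vanish for real $y$. Then $g\mapsto g-\int_0^\infty h(\cdot-x)g(x)\,dx$ is a Fredholm operator on $X_0$, and its index is minus the winding number of the symbol.

\begin{table}[t]
\caption{Main Symbols}\label{tab}
\centering
\begin{tabular}{c|l}
\hline
$f$, $\beta_c$ & free energy and critical inverse temperature\\
$\eps$, $\Gamma$ & $\eps=\sin(\theta/2)=e^{-\Gamma/2}$ for the Fourier mode $\theta$\\
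$M_j$ & matrix of the Riccati map of row $j$\\
$\Lambda$ & Lyapunov exponent of the matrices $M_j$\\
$\tau$ & memory of a string\\
$p_1$, $p_2$ & densities of the jumps $\xi_1$, $\xi_2$\\
$\alpha$ & local coordinate for $\beta$ near $\beta_c$\\
\hline
\end{tabular}
\end{table}

\section{The Layered Ising Model: Representations and Assumptions}\label{sec:model}

\subsection{Problem Setup}

\textbf{Lattice Model:} Let $(J^h_j,J^v_j)$, $j\ge1$, be i.i.d.\ copies of a pair $(J^h,J^v)$ of strictly positive random variables. Spins $\sigma_{l,j}=\pm1$ are placed on a cylinder, with $l\in\mathbb Z/N\mathbb Z$, $N$ even, and $1\le j\le n$. The partition function at inverse temperature $\beta>0$ is
\[
\mathcal Z_{N,n}=\sum_\sigma\exp\Big(\beta\sum_{j=1}^{n}\sum_lJ^h_j\sigma_{l,j}\sigma_{l+1,j}+\beta\sum_{j=1}^{n-1}\sum_lJ^v_j\sigma_{l,j}\sigma_{l,j+1}\Big),
\]
and the quenched free energy is
\[
f(\beta)=\lim_{n\to\infty}\lim_{N\to\infty}\frac1{Nn}\E\ln\mathcal Z_{N,n}.
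\]
The original model of \cite{MW} is the case of constant $J^h$. We use the variables
\begin{equation}\label{vars}
z=e^{4\beta J^h},\qquad t=\tanh^2(\beta J^v),\qquad \xi_1=\ln z,\qquad \xi_2=-\ln t,\qquad \zeta=\xi_1-\xi_2,
\end{equation}
with a subscript $j$ on $z$, $t$, and $\zeta$ when they refer to row $j$.

\textbf{Moments: Assumption M.1} All moments of $J^h$ and $J^v$ are finite, and $\E|\ln J^v|^4<\infty$.

\textbf{Nondegeneracy: Assumption D.1} For every $\beta>0$, $\Pb(\zeta\ne0)>0$.

\begin{remark}
The equation $\zeta=0$ is Onsager's criticality condition $\sinh(2\beta J^h)\sinh(2\beta J^v)=1$. Hence D.1 holds whenever $J^h$ and $J^v$ are independent and not both constant. Some such assumption is necessary, as the homogeneous model shows.
\end{remark}

Under M.1, the function $\beta\mapsto\E\zeta$ has a strictly positive derivative and increases from $-\infty$ to $\infty$. Its unique zero $\beta_c$ is the critical point identified in \cite{MW}. The next assumption is used only for the second theorem.

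\textbf{Analytic Densities: Assumption A.1} The variables $J^h$ and $J^v$ are independent. For $i=1,2$, $\xi_i$ has a strictly positive density $p_i(x;\beta)$ on $(0,\infty)$. Every $\beta_0>0$ is the center of a complex disc on which $p_i$ extends to a function that is holomorphic in $\beta$, is $C^1$ in $x$, and satisfies
\begin{equation}\label{A1}
|p_i(x;\beta)|+\min(x,1)\,|\partial_xp_i(x;\beta)|\le Cx^{2\gamma-1}e^{-2\gamma x}
\end{equation}
for some $\gamma\in(0,1/2)$.

The bound \eqref{A1} gives exponential moments for $J^h$, $J^v$, and $|\ln J^v|$. Thus A.1 implies M.1 and D.1.

\subsection{An Example of Couplings with Analytic Densities}\label{sec:example}

Let $J^h$ and $J^v$ be independent and Gamma distributed, with arbitrary parameters. If $J$ has shape $a$ and rate $b$, then $\beta J$ has density $\phi(y)=C\beta^{-a}y^{a-1}e^{-by/\beta}$. With the appropriate parameters in each case,
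\[
p_1(x)=\frac{\phi(x/4)}4,\qquad p_2(x)=\frac{\phi(\ell(x))}{4\sinh(x/2)},\qquad \ell(x)=\tfrac12\ln\coth(x/4).
\]
On a small disc around $\beta_0$ we have $\operatorname{Re}(b/\beta)\ge c$. Also, $\ell(x)=\frac12\ln(4/x)+o(1)$ as $x\to0$, and $\ell(x)\sim e^{-x/2}$ as $x\to\infty$. Hence $|p_i|\le Cx^{2\gamma-1}e^{-2\gamma x}$ for small $\gamma$, and $|\partial_xp_i/p_i|\le C/\min(x,1)$. So A.1 holds. It also holds for finite mixtures of Gamma laws, which are weakly dense among all laws on $(0,\infty)$.

\subsection{Prior Work: The Transfer Matrix Formula}

We recall the decomposition of Schultz, Mattis, and Lieb \cite{SML}. Let $\Theta_N=\{(2l-1)\pi/N:1\le l\le N/2\}$. The operators $\mathsf Y=\sum_l\sigma^z_l\sigma^z_{l+1}$ and $\mathsf X=\sum_l\sigma^x_l$ have a common invariant subspace, unitarily equivalent to $\bigotimes_{\theta\in\Theta_N}\mathbb C^2$, on which
\[
\mathsf Y=\sum_\theta(4P_1-2),\qquad \mathsf X=\sum_\theta(4P_2-2).
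\]
In the factor $\theta$, $P_i$ is the orthogonal projection onto a unit vector $v_i$, and $\langle v_1,v_2\rangle=\eps:=\sin(\theta/2)$. The vector $\bigotimes_\theta v_2$ is the normalized sum of all spin configurations of a row.

The transfer operators are $e^{\beta J^h\mathsf Y}$ and $(2\sinh2\beta J^v)^{N/2}e^{\xi_2\mathsf X/4}$. In the factor $\theta$ they act as $e^{-2\beta J^h}(I+(z-1)P_1)$ and $4\cosh^2(\beta J^v)(tI+(1-t)P_2)$. In the basis $(v_1,v_2)$, the two operators in parentheses have matrices
\[
A=\begin{pmatrix}z&\eps(z-1)\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}t&0\\\eps(1-t)&1\end{pmatrix}.
\]
For row $j$ put
\begin{equation}\label{M}
M_j=B_jA_j=\begin{pmatrix}t_jz_j&\eps t_j(z_j-1)\\\eps(1-t_j)z_j&1+\eps^2(1-t_j)(z_j-1)\end{pmatrix},\qquad\det M_j=e^{\zeta_j}.
\end{equation}
Let $u=(\eps,1)$, $w=(0,1)^T$, and $Q_{l,n}=uM_n\cdots M_lw$, with $Q_{l,l-1}=1$. Since $uB=u$, we obtain the layered formula of \cite{MW} in the form
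\begin{equation}\label{Z}
\mathcal Z_{N,n}=2^N\prod_{j=1}^{n-1}(2\cosh\beta J^v_j)^N\prod_{j=1}^ne^{-N\beta J^h_j}\prod_{\theta\in\Theta_N}Q_{1,n}.
\end{equation}

\subsection{A Random Riccati Representation}

On the ratio $r$ of the two coordinates of a positive vector, $A$ and $B$ act by
\begin{equation}\label{RRE}
A:\ r\mapsto zr+\eps(z-1),\qquad B:\ \frac1r\mapsto\frac1t\Big(\frac1r+\eps(1-t)\Big).
\end{equation}
These have the form of the time update and the measurement update of a scalar Kalman filter with random coefficients. Their composition $\varphi_j$ for row $j$ is an increasing Riccati map, and $r_j=\varphi_j(r_{j-1})$, $r_0=0$, is an RRE. We parametrize the modes by $\Gamma=-2\ln\eps\ge0$, so that
\begin{equation}\label{dtheta}
|d\theta|=e^{-\Gamma/2}(1-e^{-\Gamma})^{-1/2}\,d\Gamma .
\end{equation}

\begin{proposition}\label{prop:rep}
Assume M.1. For each $\theta\in(0,\pi]$, $r_n$ converges in law to an invariant measure of the RRE on $(0,\infty)$. If $r$ has this law and is independent of $z$, then
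\begin{equation}\label{Lambda}
\Lambda(\Gamma,\beta):=\lim_{n\to\infty}\E\ln\frac{Q_{1,n+1}}{Q_{1,n}}=\E\ln\Big(1+(z-1)\frac{\eps r+\eps^2}{1+\eps r}\Big).
\end{equation}
Moreover,
\begin{equation}\label{f}
f(\beta)=\E\ln(2\cosh\beta J^v)-\beta\,\E J^h+\frac1{2\pi}\int_0^\pi\Lambda\,d\theta ,
\end{equation}
and the first two terms are analytic on $(0,\infty)$.
\end{proposition}

\begin{IEEEproof}
The backward iterates $\varphi_1\circ\cdots\circ\varphi_n(0)$ have the law of $r_n$. They increase with $n$ and are bounded by $\varphi_1(\infty)<\infty$, so they converge, and the limit law is invariant. Since $uM_j=(\eps z_j,\,1+\eps^2(z_j-1))$,
\begin{equation}\label{ratio}
\frac{Q_{1,n+1}}{Q_{1,n}}=1+(z_{n+1}-1)\frac{\eps r_n+\eps^2}{1+\eps r_n}\in[1,z_{n+1}].
\end{equation}
Dominated convergence gives \eqref{Lambda}. Passing to the limit in \eqref{Z}, first in the Riemann sum over $\Theta_N$ and then in $n$, gives \eqref{f}. Finally, $\ln(2\cosh\beta J)=\beta J+\ln(1+e^{-2\beta J})$, and the last term is holomorphic in $\operatorname{Re}\beta>0$ and locally bounded there, uniformly in $J>0$.
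\end{IEEEproof}

\section{Main Results and Discussions}\label{sec:main}

The results come in two parts. The first shows that disorder removes every singularity of finite order. The second shows that, under A.1, a singularity nevertheless remains.

\subsection{Smoothness of the Free Energy}

\begin{theorem}\label{th:smooth}
Under M.1 and D.1, $f$ is infinitely differentiable on $(0,\infty)$. If, in addition, $\E e^{s(J^h+J^v)}<\infty$ for some $s>0$, then for every compact interval $I\subset(0,\infty)$ there is a constant $C$ such that
\[
\sup_{\beta\in I}|f^{(k)}(\beta)|\le C^{k+1}(k!)^4,\qquad k\ge0 .
\]
\end{theorem}

\begin{remark}
In particular, the specific heat $\beta^2f''(\beta)$ is finite and smooth at $\beta_c$. The theorem applies to constant $J^h$ and any nonconstant $J^v$ satisfying M.1. Thus an arbitrarily small density of rows with a different vertical coupling destroys the Onsager singularity. No density is required of the disorder.
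\end{remark}

\subsection{The Singularity at the Critical Point}

\begin{theorem}\label{th:sing}
Under A.1, $f$ is real analytic on $(0,\infty)\setminus\{\beta_c\}$. At $\beta_c$ it is infinitely differentiable, and its Taylor series has radius of convergence zero.
\end{theorem}

\begin{remark}
Theorem~\ref{th:sing} exhibits a phase transition of infinite order for every law of Section~\ref{sec:example}. Assumption A.1 excludes constant $J^h$ and bounded disorder. In those cases we prove the smoothness half of the McCoy--Wu prediction, but not the non-analyticity half.
\end{remark}

\section{Some Intermediate Results}\label{sec:strings}

In this section M.1 and D.1 hold, and $\beta$ ranges over a compact interval $I\subset(0,\infty)$. Constants may depend on $I$ and on the disorder law, but not on $\theta$ or $n$.

\subsection{Strings and Their Memory}

\begin{definition}[Memory of a String]
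A string of length $m$ is a tuple $(M_m,\dots,M_1)$ of matrices of the form \eqref{M}. Its value is $\Pi=M_m\cdots M_1$, and its memory is
\[
\tau(\Pi)=\frac{\det\Pi}{\Pi_{11}\Pi_{22}}\in(0,1].
\]
\end{definition}

If $\varphi$ is the Riccati map of $\Pi$, then $\tau(\Pi)=1-\varphi(0)/\varphi(\infty)$. So a string with small memory sends all initial conditions to nearly the same point. Such strings play the role that long runs of the centralized Riccati operator play in \cite{LKMPC}.

\begin{lemma}\label{lem:string}
(i) $\tau(\Pi\Pi')\le\tau(\Pi)\tau(\Pi')$.

(ii) Let $\nu_j=t_j(1-t_j)(1-1/z_j)$. For a string of length $m\ge3$,
\begin{equation}\label{reset}
\frac1{\tau(\Pi)}\ge1+\eps^2\nu_1\nu_me^{|\Sigma|},\qquad\Sigma=\sum_{j=2}^{m-1}\zeta_j .
\end{equation}

(iii) For the random string of length $n$,
\begin{equation}\label{cost}
\E\,\tau(M_n\cdots M_1)\le C\exp\big(-cn/(1+\Gamma)^2\big).
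\end{equation}
\end{lemma}

\begin{IEEEproof}
(i) The determinant is multiplicative, and $(\Pi\Pi')_{ii}\ge\Pi_{ii}\Pi'_{ii}$.

(ii) Expand each diagonal entry of $\Pi$ as a sum over paths in $\{1,2\}$. Keep only the constant path and the path that leaves at the first step and returns at the last. By \eqref{M},
\[
\frac{\Pi_{11}}{\det\Pi}\ge1+\eps^2\,\frac{1-t_1}{t_1}\Big(1-\frac1{z_m}\Big)e^{-\Sigma},\qquad
\Pi_{22}\ge1+\eps^2t_1(z_1-1)(1-t_m)z_me^{\Sigma}.
\]
The coefficients of $\eps^2e^{\mp\Sigma}$ are both at least $\nu_1\nu_m$. Multiplying the two bounds gives \eqref{reset}.

(iii) On $I$, $\E\zeta^4$ is bounded, and $\E\zeta^2$ is continuous and positive, hence bounded below. Put $l=m-2$. Then $\E\Sigma^2\ge l\,\E\zeta^2\ge cl$, and
\[
\E\Sigma^4\le8\big(l^4(\E\zeta)^4+3l^2(\operatorname{Var}\zeta)^2+l\,\E(\zeta-\E\zeta)^4\big)\le C(\E\Sigma^2)^2 .
\]
The Paley--Zygmund inequality gives $\Pb(|\Sigma|\ge c\sqrt l\,)\ge c$. Choose $\nu>0$ with $\Pb(\inf_I\nu_1\ge\nu)\ge1/2$, and take $m=\lceil C(1+\Gamma)^2\rceil$ with $C$ large. The variables $\nu_1$, $\nu_m$, and $\Sigma$ are independent. So, with probability bounded below, $\nu_1,\nu_m\ge\nu$ and $|\Sigma|\ge\Gamma-2\ln\nu$. On this event $\tau\le1/2$ by \eqref{reset}. Hence $\E\tau\le1-c$ for a string of length $m$. Split a string of length $n$ into $\lfloor n/m\rfloor$ independent blocks and a remainder, and apply (i).
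\end{IEEEproof}

\subsection{Expansion of the Lyapunov Exponent}

Define
\[
R_0=Q_{1,1},\qquad R_n=\frac{Q_{1,n+1}\,Q_{2,n}}{Q_{1,n}\,Q_{2,n+1}}\quad(n\ge1).
\]
Since the rows are i.i.d., the expectations $\E\ln R_n$ telescope, and \eqref{Lambda} becomes
\begin{equation}\label{series}
\Lambda=\sum_{n\ge0}\E\ln R_n .
\end{equation}
Let $\Pi_n=M_n\cdots M_2$, which is the identity for $n\le1$. Let $\tau_n=\tau(\Pi_n)$ and $V_n=\sum_{j=1}^{n+1}(1+J^h_j+J^v_j)$.

\begin{lemma}\label{lem:R}
For all $n,k\ge0$ and $\beta\in I$,
\begin{align}
0\le\ln R_n&\le2(1+\ln z_{n+1})\,\tau_n,\label{Rreal}\\
|\partial_\beta^k\ln R_n|&\le k!\,(CV_n)^{k+1}\tau_n,\label{Rder}
\end{align}
where $C$ does not depend on $k$.
\end{lemma}

\begin{IEEEproof}
By \eqref{ratio}, $R_n\le z_{n+1}$ and $R_0\ge1$. For $n\ge1$ put $u'=uM_{n+1}$ and $w'=M_1w$. The four factors of $R_n$ are the entries of the product of $\Pi_n$ with the matrix with rows $u',u$ on the left and the matrix with columns $w',w$ on the right. Taking the determinant gives
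\begin{equation}\label{y}
y_n:=1-\frac1{R_n}=\frac{\eps(1-\eps^2)(z_{n+1}-1)\cdot\det\Pi_n\cdot\eps t_1(z_1-1)}{Q_{1,n+1}\,Q_{2,n}} .
\end{equation}
We have $Q_{1,n+1}\ge\eps z_{n+1}\cdot(\Pi_n)_{11}\cdot\eps t_1(z_1-1)$ and $Q_{2,n}\ge(\Pi_n)_{22}$. Thus $0\le y_n\le\tau_n$. If $\tau_n\le1/2$, then $\ln R_n\le2\tau_n$. Otherwise $\ln R_n\le\ln z_{n+1}\le2\tau_n\ln z_{n+1}$. This proves \eqref{Rreal}.

Now fix $\beta_0\in I$. In the half-plane $\operatorname{Re}\beta\ge\frac12\min I$, the functions $z$, $z-1$, $t$, and $1-t$ are holomorphic and nonzero. Their logarithmic derivatives are
\[
4J^h,\qquad\frac{4J^h}{1-e^{-4\beta J^h}},\qquad\frac{4J^v}{\sinh2\beta J^v},\qquad-2J^v\tanh\beta J^v,
\]
and each is bounded in modulus by $C(1+J^h+J^v)$. Every $Q$ in $R_n$ is a sum of monomials in these functions. The coefficients are nonnegative and independent of $\beta$, and each monomial contains at most two factors from each row.

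Choose $c$ small. On the disc $|\beta-\beta_0|\le c/V_n$, the ratio of each monomial to its value at $\beta_0$ is then within $1/9$ of $1$. By convexity, the same holds for each $Q$. Therefore $\ln R_n$ is holomorphic on the disc and differs from its value at $\beta_0$ by at most $1$. The numerator of \eqref{y} is a single monomial, so $|y_n(\beta)|\le2y_n(\beta_0)$ as well.

If $\tau_n(\beta_0)\le1/4$, it follows that $|\ln R_n(\beta)|=|\ln(1-y_n(\beta))|\le4\tau_n(\beta_0)$. Otherwise, $|\ln R_n(\beta)|\le1+\ln z_{n+1}(\beta_0)\le CV_n\tau_n(\beta_0)$. In both cases Cauchy's estimate gives \eqref{Rder}.
\end{IEEEproof}

\section{Invariant Measures Near the Critical Point}\label{sec:inv}

In this section A.1 holds, and $\beta$ lies in a small complex disc around $\beta_c$. For complex $\beta$, the symbol $\E$ means integration against the complex densities $p_i$, which still have integral $1$. We first write equations for the invariant measure, then solve their two limiting forms, and finally match the solutions.

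Extend $p_i$ by zero to the negative axis. For $0<h\le1$, \eqref{A1} gives $\int e^{\gamma x}|p_i(x+h)-p_i(x)|\,dx\le Ch^{\gamma}$: use the bound on $p_i$ for $x\le h$ and the bound on $\partial_xp_i$ for $x>h$. Consequently, if $|g(x)|\le e^{\rho x}$ with $|\rho|\le\gamma$, then
\begin{equation}\label{holder}
|(p_i*g)(x)|\le Ce^{\rho x},\qquad|(p_i*g)(x+h)-(p_i*g)(x)|\le Ch^\gamma e^{\rho x}\qquad(x\ge0).
\end{equation}

\subsection{The Stationary Equations}

Introduce the coordinates $x_1=\ln(1+r/\eps)$ and $x_2=\ln(1+1/(\eps r))$. By \eqref{RRE}, the step $A$ adds $\xi_1$ to $x_1$, and the step $B$ adds $\xi_2$ to $x_2$. The coordinates are related by $x_{i'}=\iota(x_i)$, where
\[
\iota(x)=\ln\Big(1+\frac{e^\Gamma}{e^x-1}\Big)
\]
is a decreasing involution of $[0,\infty]$. Define operators on $\mathcal C$ by $S_ig=(p_i*g)\circ\iota$.

For real $\beta$, let $g_i$ be the stationary distribution function of $x_i$ just before $\xi_i$ is added. Just after the jump, the distribution function is $p_i*g_i$. Hence $(g_1,g_2)\in\mathcal C^2$ solves
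\begin{equation}\label{system}
g_1+S_2g_2=\omega,\qquad g_2+S_1g_1=\omega
\end{equation}
with $\omega=1$. Since $\eps r/(1+\eps r)=e^{-x_2}$, integration by parts in \eqref{Lambda} gives
\begin{equation}\label{LambdaPsi}
\Lambda=\Psi(\infty)-\int_0^\infty\Psi'(x)\,(p_2*g_2)(x)\,dx,\qquad
\Psi(x)=\E\ln\Big(1+(e^{\xi_1}-1)\big(\eps^2+(1-\eps^2)e^{-x}\big)\Big).
\end{equation}
The $x$-derivative of the logarithm has modulus at most $\min(1,e^{\xi_1-x})$. Thus, also for complex $\beta$,
\begin{equation}\label{Psibounds}
|\Psi'(x)|\le Ce^{-\gamma x},\qquad|\Psi(\infty)|\le Ce^{-\gamma\Gamma}.
\end{equation}

\begin{lemma}\label{lem:fred}
(i) Fix $\Gamma$. Suppose that, for $\beta$ in some set, \eqref{system} with $\omega=0$ has only the zero solution. Then \eqref{system} with $\omega=1$ is uniquely solvable on a neighborhood of that set, and \eqref{LambdaPsi} defines there a holomorphic function that equals $\Lambda$ at real points.

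(ii) For each $\Gamma_0$ there is a disc around $\beta_c$ on which $\Lambda$ is holomorphic and bounded, uniformly in $\Gamma\le\Gamma_0$.
\end{lemma}

\begin{IEEEproof}
Let $S(g_1,g_2)=(S_2g_2,S_1g_1)$. This operator depends holomorphically on $\beta$, and its dependence is norm-continuous uniformly in $\Gamma$.

(i) For $\|g\|\le1$, \eqref{holder} gives $|S_ig(x)|\le C\min(1,\iota(x)^\gamma)$, which tends to $0$ as $x\to\infty$. So the functions $p_{i'}*S_ig$ are equicontinuous and tend to $0$ uniformly at infinity. By the Arzel\`a--Ascoli theorem, $S^2$ is compact. Hence $I+S$ is invertible whenever it is injective, and its inverse is holomorphic.

(ii) At $\beta_c$ the operator $S_{i'}S_i$ is positive, and
\[
S_{i'}S_i1(x)=\Pb\big(\xi_{i'}<\iota(x),\ \xi_i<\iota(\iota(x)-\xi_{i'})\big).
\]
If $\iota(x)\le2$, this is at most $\Pb(\xi_{i'}<2)<1$. Otherwise it is at most $1-\Pb(\xi_{i'}<1)\,\Pb(\xi_i>\iota(1))$. Thus $\|S^2\|\le1-c$ for $\Gamma\le\Gamma_0$, and such a bound persists near $\beta_c$. A Neumann series and \eqref{Psibounds} finish the proof.
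\end{IEEEproof}

\subsection{The Half-Line Problems}

As $\Gamma\to\infty$, the operator $S_{i'}S_i$ converges pointwise to
\[
T_ig(x)=\int_0^\infty p_{i'}(\xi)\,(p_i*g)\big(\ln(1+e^\xi(e^x-1))\big)\,d\xi .
\]
For large $x$, this is close to the transition operator of the random walk with steps $\xi_{i'}-\xi_i$.

The function $(\E e^{s(\xi_2-\xi_1)}-1)/s$ is holomorphic near $(s,\beta)=(0,\beta_c)$ and vanishes at that point. Its partial derivatives there are $\frac12\operatorname{Var}\zeta$ and $-\partial_\beta\E\zeta$, both nonzero. So it has a holomorphic root $s=\alpha(\beta)$ with $\alpha(\beta_c)=0$ and $\alpha'(\beta_c)\ne0$, which is real for real $\beta$. We use $\alpha$ as a local coordinate in place of $\beta$, and we put $\alpha_1=\alpha$ and $\alpha_2=-\alpha$.

\begin{lemma}\label{lem:half}
There are $\eta\in(0,\gamma/2)$ and a disc around $\beta_c$ on which the following hold for $i=1,2$.

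(i) $T_i$ has a fixed point $H_i=e_{\alpha_i}+c_i+h_i\in X_\eta$. Here $c_i\in\mathbb C$ and $h_i\in X_{-\eta}$ are holomorphic in $\beta$ and real for real $\beta$. At $\beta_c$, $H_i\ge0$.

(ii) For every $g\in X_\eta$ there is $a\in\mathbb C$ such that $\|g-aH_i\|_\eta\le C\|(I-T_i)g\|_\eta$.
\end{lemma}

The proof is given in Appendix~\ref{app:half}.

\subsection{Matching the Two Solutions}

\begin{lemma}\label{lem:match}
There are functions $F(\alpha)$ and $b(\alpha)$, holomorphic near $0$ and real for real $\alpha$, with $F(0)>0$, that have the following property. For each $\kappa\in(0,1)$ there are $\Gamma_0$ and $C$ such that, for $\Gamma\ge\Gamma_0$, $\Lambda$ is holomorphic on the disc
\begin{equation}\label{disc}
|\alpha|\le2\pi(1-\kappa)/\Gamma
\end{equation}
and satisfies there
\begin{equation}\label{crossover}
\Big|\Lambda-\frac{F(\alpha)\,\alpha}{1-e^{-\alpha(\Gamma+b(\alpha))}}\Big|\le Ce^{-\eta\Gamma/3}.
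\end{equation}
\end{lemma}

The proof is given in Appendix~\ref{app:match}. At $\alpha=0$, \eqref{crossover} has the form obtained in \cite{GG}. For our purposes it is essential that the exponent $\eta/3$ does not depend on $\kappa$.

\section{Proofs of Theorems~\ref{th:smooth} and~\ref{th:sing}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:smooth}}

Since $\tau_n\le1$, the bound \eqref{Rder} allows differentiation of $\E\ln R_n$ under the expectation. By \eqref{Rder}, \eqref{cost}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{term}
\sup_{\beta\in I}|\partial_\beta^k\,\E\ln R_n|\le k!\,C^{k+1}\big(\E V_n^{2k+2}\big)^{1/2}\exp\big(-cn/(1+\Gamma)^2\big).
\end{equation}
By M.1 and Minkowski's inequality, $(\E V_n^{2k+2})^{1/2}\le C_k(n+1)^{k+1}$. So \eqref{series} may be differentiated term by term, and
\begin{equation}\label{polylog}
\sup_{\beta\in I}|\partial_\beta^k\Lambda(\Gamma,\beta)|\le C_k(1+\Gamma)^{2k+4}.
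\end{equation}
By \eqref{dtheta}, the right side is integrable in $\theta$. Hence \eqref{f} is infinitely differentiable.

For the quantitative bound, note that the modes with $\Gamma>n^{1/3}$ have measure at most $\pi e^{-n^{1/3}/2}$. Therefore
\begin{equation}\label{third}
\int_0^\pi\exp\big(-cn/(1+\Gamma)^2\big)\,d\theta\le Ce^{-c'n^{1/3}}
\end{equation}
for some $c'>0$. The exponential moment gives $\Pb(V_n>C(n+1)+y)\le e^{-sy}$, and so $(\E V_n^{2k+2})^{1/2}\le C^{k+1}(n+k+1)^{k+1}$. Integrating \eqref{term} and summing over $n$, we obtain
\[
\sup_{I}|f^{(k)}|\le k!\,C^{k+1}\sum_{n\ge0}(n+k+1)^{k+1}e^{-c'n^{1/3}}\le C^{k+1}(k!)^4 .
\]
This proves the theorem. \hfill$\blacksquare$

\begin{remark}
The estimate \eqref{third} balances two costs: $\Gamma/2$ for selecting a mode, and a multiple of $n/\Gamma^2$ for a string of that mode to keep its memory. The same exponent $1/3$ appears in the renormalization prediction for the mean gap of the critical quantum chain \cite{FY}.
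\end{remark}

\subsection{Proof of Theorem~\ref{th:sing}}

Smoothness follows from Theorem~\ref{th:smooth}. We first prove analyticity at a point $\beta_0\ne\beta_c$, by continuing the probability weights as in \cite{Peres}. Let $\pm$ be the sign of $\E\zeta$ at $\beta_0$. For small $s\in(0,\gamma)$ we have $\E e^{\mp s\zeta}<1$ at $\beta_0$. By dominated convergence,
\[
\iint e^{\mp s(x-y)}\,|p_1(x;\beta)\,p_2(y;\beta)|\,dx\,dy\le\vartheta<1
\]
on a complex disc around $\beta_0$. The variable $R_n$ depends only on $\eps$ and on the jumps $\xi_1,\xi_2$ of the first $n+1$ rows. So $\E\ln R_n$ is the integral of a fixed function against a product of densities, and it is holomorphic on the disc. For $n\ge4$, \eqref{Rreal}, \eqref{reset}, and $\tau_n\le\tau_n^s$ give
\[
0\le\ln R_n\le2(1+\ln z_{n+1})\,(\eps^2\nu_2\nu_n)^{-s}\exp\Big(\mp s\sum_{j=3}^{n-1}\zeta_j\Big).
\]
By \eqref{A1}, $\nu_j^{-s}$ is integrable against $|p_1p_2|$. Hence $|\E\ln R_n|\le C\eps^{-2s}\vartheta^n$ on the disc. For $n\le3$ the same bound follows from $0\le\ln R_n\le\ln z_{n+1}$. Since $2s<1$, the series \eqref{series} can be summed and integrated in $\theta$, uniformly on the disc. Thus $f$ is analytic at $\beta_0$.

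We now consider $\beta_c$. Put $\delta=\eta/3$, and choose $\kappa$ so small that
\begin{equation}\label{kappa}
(1+2\delta)(1-\kappa)>1 .
\end{equation}
Take $\Gamma_0>|b(0)|+1$ as in Lemma~\ref{lem:match}. By Lemma~\ref{lem:fred}(ii), the modes with $\Gamma\le\Gamma_0$ contribute to \eqref{f} a function that is analytic at $\beta_c$.

Let $G(y)=y/(1-e^{-y})$ and $U(\alpha)=F(\alpha)e^{b(\alpha)/2}$. For $\Gamma>\Gamma_0$ define $\mathcal E$ by
\begin{equation}\label{E}
(1-e^{-\Gamma})^{-1/2}\Lambda=F(\alpha)\frac{G\big(\alpha(\Gamma+b(\alpha))\big)}{\Gamma+b(\alpha)}+U(\alpha)\,\mathcal E(\Gamma,\alpha).
\end{equation}
By Lemma~\ref{lem:match}, $\mathcal E$ is holomorphic on the disc \eqref{disc} and $|\mathcal E|\le Ce^{-\delta\Gamma}$ there. For real $\alpha$ in a fixed neighborhood of $0$, every $\alpha$-derivative of each term of \eqref{E} is bounded by a polynomial in $\Gamma$, by \eqref{polylog} and the form of $G$. We may therefore differentiate under the integrals below.

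Multiply \eqref{E} by $e^{-\Gamma/2}$ and integrate over $\Gamma>\Gamma_0$. In the first term on the right, substitute $x=\Gamma+b(\alpha)$. Moving the lower limit from $\Gamma_0+b(\alpha)$ back to $\Gamma_0$ changes the result by a function analytic at $0$. Thus, for real $\alpha$ near $0$,
\begin{equation}\label{decomp}
f=f_0(\alpha)+\frac{U(\alpha)}{2\pi}\big(\Phi_1(\alpha)+\Phi_2(\alpha)\big),
\end{equation}
where $f_0$ is analytic at $0$ and
\[
\Phi_1(\alpha)=\int_{\Gamma_0}^\infty e^{-x/2}\,G(\alpha x)\,\frac{dx}x,\qquad
\Phi_2(\alpha)=\int_{\Gamma_0}^\infty e^{-\Gamma/2}\,\mathcal E(\Gamma,\alpha)\,d\Gamma .
\]

For even $k\ge2$, Euler's formula for the Bernoulli numbers shows that the $k$th Taylor coefficient of $G$ has modulus at least $2(2\pi)^{-k}$. Also, $\int_{\Gamma_0}^\infty e^{-x/2}x^{k-1}dx\sim2^k(k-1)!$. So, for large even $k$,
\[
\frac{|\Phi_1^{(k)}(0)|}{k!}\ge\frac{(k-1)!}{\pi^k}.
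\]
This is the mechanism of divergence in the approximation of \cite{MW,CGG}. On the other hand, Cauchy's estimate on the disc \eqref{disc} gives
\[
\frac{|\Phi_2^{(k)}(0)|}{k!}\le C\int_0^\infty e^{-(1/2+\delta)\Gamma}\Big(\frac{\Gamma}{2\pi(1-\kappa)}\Big)^kd\Gamma\le\frac{C\,k!}{\big(\pi(1+2\delta)(1-\kappa)\big)^k}.
\]
By \eqref{kappa}, this is exponentially smaller than the lower bound for $\Phi_1$. Hence the Taylor series of $\Phi_1+\Phi_2$ at $0$ has radius of convergence zero. Since $U$ is analytic with $U(0)\ne0$, and $\beta\mapsto\alpha$ is an analytic change of coordinate, \eqref{decomp} gives the same conclusion for $f$ at $\beta_c$. \hfill$\blacksquare$

\section{Conclusions}\label{sec:concl}

We have represented each Fourier mode of the layered Ising model as an RRE and estimated the probability that a string of its Riccati maps retains the initial condition. This estimate shows that nondegenerate i.i.d.\ layered disorder of any strength, under mild moment conditions, makes the free energy infinitely differentiable at every temperature. For couplings with analytic densities, we have also determined the Lyapunov exponent for complex temperatures near the critical one, and deduced that $\beta_c$ is the only point at which the free energy fails to be analytic. Non-analyticity at $\beta_c$ for constant horizontal coupling, and for bounded or discrete disorder, is not settled here. In those cases a change of temperature is not an analytic perturbation of the law of the Riccati maps, and Section~\ref{sec:inv} does not apply.

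\appendices

\section{Proof of Lemma~\ref{lem:half}}\label{app:half}

\emph{Step 1: Comparison with a Wiener--Hopf operator.} Let
\[
W_ig(x)=\int_0^\infty p_{i'}(\xi)\,(p_i*g)(x+\xi)\,d\xi=\E\big[g(x+\xi_{i'}-\xi_i);\ x+\xi_{i'}-\xi_i>0\big].
\]
The point $\ln(1+e^\xi(e^x-1))$ lies in $[x,x+\xi]$, and for $x\ge1$ it is within $2e^{-x}$ of $x+\xi$. By \eqref{holder}, for $|\rho|\le\gamma/2$,
\begin{equation}\label{TW}
|(T_i-W_i)g(x)|\le C\|g\|_\rho\,e^{(\rho-\gamma)x}.
\end{equation}
By \eqref{holder} and dominated convergence, $T_i$ and $W_i$ map the unit ball of $X_\rho$ to families that are equicontinuous on compact sets. Together with \eqref{TW}, this shows that $T_i-W_i$ is compact on $X_\rho$. Both operators depend holomorphically on $\beta$.

\emph{Step 2: The index at $\beta_c$.} Let $\chi(s)=1-\E e^{s(\xi_{i'}-\xi_i)}$. After conjugation by $e^{\rho x}$, $I-W_i$ is a Wiener--Hopf operator on $X_0$ whose symbol is the restriction of $\chi$ to the line $\operatorname{Re}s=\rho$. Put $q(s)=\chi(s)(s^2-1)/s^2$. Since $\E\zeta=0$, $q$ is holomorphic at $0$, and $q(0)=\frac12\operatorname{Var}\zeta>0$. For real $y\ne0$,
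\[
\operatorname{Re}q(\mathrm iy)=(1+y^{-2})\,\E(1-\cos y\zeta)>0 .
\]
By the Riemann--Lebesgue lemma, $q(s)\to1$ as $|\operatorname{Im}s|\to\infty$, uniformly for $|\operatorname{Re}s|\le\gamma/2$. Hence $\operatorname{Re}q>0$ on a strip $|\operatorname{Re}s|\le\eta$, for some $\eta\in(0,\gamma/2)$.

On the lines $\operatorname{Re}s=\pm\eta$, $\chi$ therefore has the winding numbers of $s^2/(s^2-1)$, which are $\pm1$. By Krein's theorem and Step 1, $I-T_i$ is Fredholm on $X_\eta$ and on $X_{-\eta}$, and the two indices are $1$ and $-1$ in some order. The space $X_{-\eta}$ is dense in $X_\eta$, so on passing to $X_\eta$ the kernel can only grow and the cokernel can only shrink. Thus the index is $1$ on $X_\eta$ and $-1$ on $X_{-\eta}$.

\emph{Step 3: The fixed point.} At $\beta_c$, $T_i$ is the transition operator of the chain
\[
x\mapsto\ln(1+e^{\xi_{i'}}(e^x-1))-\xi_i,
\]
killed on leaving $(0,\infty)$. The new position is at most $x+\xi_{i'}-\xi_i$. A centered nondegenerate random walk becomes negative almost surely, so $T_i^n1\to0$ pointwise. It follows that a bounded fixed point of $T_i$ is zero, and that a real fixed point bounded from below is nonnegative.

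For all $\beta$ in the disc, $|(I-T_i)1(x)|\le Ce^{-\gamma x}$. So $I-T_i$ maps $\mathbb C\oplus X_{-\eta}$ to $X_{-\eta}$. At $\beta_c$ this map has index $0$ and is injective. It is therefore invertible near $\beta_c$, with a holomorphic inverse.

Shrink the disc so that $|\alpha|\le\eta/2$. Then $|e_{\alpha_i}(x)|\le Ce^{\eta|x|}$ on $\mathbb R$, and $e_{\alpha_i}\in X_\eta$. By the definition of $\alpha$, $\E\,e_{\alpha_i}(x+\xi_{i'}-\xi_i)=e_{\alpha_i}(x)$. Hence
\[
|(I-W_i)e_{\alpha_i}(x)|\le C\int_x^\infty|p_i(\xi)|e^{\eta\xi}\,d\xi\le Ce^{(\eta-\gamma)x}.
\]
By \eqref{TW}, $(I-T_i)e_{\alpha_i}$ obeys the same bound. Since $\eta-\gamma<-\eta$, it is a holomorphic function of $\beta$ with values in $X_{-\eta}$. Let $c_i+h_i\in\mathbb C\oplus X_{-\eta}$ be the unique solution of $(I-T_i)(c_i+h_i)=-(I-T_i)e_{\alpha_i}$. It is real for real $\beta$, by uniqueness. At $\beta_c$, $H_i(x)=x+c_i+o(1)$ is bounded from below, hence nonnegative. This proves (i).

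\emph{Step 4: The estimate.} At $\beta_c$, the range of $I-T_i$ on $X_\eta$ is closed, and by Step 3 it contains the dense subspace $X_{-\eta}$. So $I-T_i$ is onto. Its index is $1$, so its kernel is spanned by $H_i$. Choose $x_0$ with $H_i(x_0)\ne0$. Then $g\mapsto((I-T_i)g,\,g(x_0))$ is an isomorphism from $X_\eta$ to $X_\eta\times\mathbb C$. Near $\beta_c$ it remains an isomorphism, with uniformly bounded inverse. Applying the inverse to the image of $g-aH_i$, with $a=g(x_0)/H_i(x_0)$, proves (ii). \hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:match}}\label{app:match}

Let $\Gamma$ be large and let $\alpha$ satisfy \eqref{disc}. Constants may depend on $\kappa$. Let $(g_1,g_2)\in\mathcal C^2$ be any solution of \eqref{system} with a constant $\omega$, and put $K=|\omega|+\|g_1\|+\|g_2\|$.

\emph{Step 1: Each $g_i$ is close to a multiple of $H_i$.} Eliminating $g_{i'}$ from \eqref{system} gives
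\[
g_i(x)=\omega\int_{\iota(x)}^\infty p_{i'}(\xi)\,d\xi+\int_0^{\iota(x)}p_{i'}(\xi)\,(p_i*g_i)\big(\iota(\iota(x)-\xi)\big)\,d\xi .
\]
For $\xi<\iota(x)$, a direct computation shows that
\[
e^{\iota(\iota(x)-\xi)}-1=\frac{e^\xi(e^x-1)}{1-e^{-\Gamma}(e^x-1)(e^\xi-1)} .
\]
Note that $\iota(x)\ge\Gamma-x$. If $x+\xi\le\Gamma-1$, then $\xi<\iota(x)$, and $\iota(\iota(x)-\xi)$ is within $2e^{x+\xi-\Gamma}$ of $\ln(1+e^\xi(e^x-1))$. Use \eqref{holder} for these $\xi$, and use $|p_i*g_i|\le CK$ for the others. The result is
\[
|(I-T_i)g_i(x)|\le CK\min(1,e^{\gamma(x-\Gamma)})\le CKe^{\eta(x-\Gamma)} .
\]
By Lemma~\ref{lem:half}(ii), there are numbers $a_i$ such that
\begin{equation}\label{close}
|g_i(x)-a_iH_i(x)|\le CKe^{\eta(x-\Gamma)},\qquad x\ge0 .
\end{equation}
Evaluating at a fixed point $x_0$ where $H_i$ does not vanish shows that $|a_i|\le CK$.

\emph{Step 2: Matching.} Let $x\in[\Gamma/3,2\Gamma/3]$. Then $\iota(x)=\Gamma-x+O(e^{-\Gamma/3})$. By \eqref{holder}, \eqref{close}, and Lemma~\ref{lem:half}(i),
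\begin{align*}
g_1(x)&=a_1\big(e_\alpha(x)+c_1\big)+O(Ke^{-\eta\Gamma/3}),\\
S_2g_2(x)&=a_2\big(\E\,e_{-\alpha}(\Gamma-x-\xi_2)+c_2\big)+O(Ke^{-\eta\Gamma/3}).
\end{align*}
In the second line, the part of the expectation with $\xi_2>\Gamma-x$ is $O(e^{(\eta-\gamma)\Gamma/3})$ and has been absorbed in the error.

Put $m=\E e^{\alpha\xi_2}$ and $\mu=me^{-\alpha\Gamma}$. Then $\E\,e_{-\alpha}(\Gamma-x-\xi_2)=(1-\mu)/\alpha-\mu e_\alpha(x)$; here and below, values at $\alpha=0$ are defined by continuity. The first equation of \eqref{system} becomes
\begin{equation}\label{matching}
(a_1-\mu a_2)\big(e_\alpha(x)+c_1\big)+a_2D=\omega+O(Ke^{-\eta\Gamma/3}),\qquad D=\mu c_1+c_2+\frac{1-\mu}\alpha .
\end{equation}
Define
\[
b(\alpha)=-\frac1\alpha\ln\frac{m(1-\alpha c_1)}{1+\alpha c_2}.
\]
This is holomorphic near $0$, because the argument of the logarithm equals $1$ at $\alpha=0$. Then
\begin{equation}\label{D}
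D=(1+\alpha c_2)\,\frac{1-e^{-\alpha(\Gamma+b)}}{\alpha}.
\end{equation}
The function $(1-e^{-y})/y$ has no zeros in $|y|<2\pi$. By \eqref{disc}, we therefore have $|D|\ge c\Gamma$ and $|e_\alpha(2\Gamma/3)-e_\alpha(\Gamma/3)|\ge c\Gamma$. Also, $|\mu|\le C$, and both $|e_\alpha|$ and $|H_i|$ are at most $C\Gamma$ on $[0,\Gamma]$. Subtracting \eqref{matching} at $x=\Gamma/3$ from \eqref{matching} at $x=2\Gamma/3$, and then substituting back, gives
\begin{equation}\label{a}
a_1-\mu a_2=O(Ke^{-\eta\Gamma/3}/\Gamma),\qquad a_2D=\omega+O(Ke^{-\eta\Gamma/3}).
\end{equation}

\emph{Step 3: Uniqueness and boundedness.} By \eqref{a} and \eqref{close},
\[
|g_i(x)|\le C|\omega|+CKe^{-\eta\Gamma/3},\qquad0\le x\le2\Gamma/3,\quad i=1,2 .
\]
If $x>2\Gamma/3$, then $\iota(x)<2\Gamma/3$, and $g_i(x)=\omega-(p_{i'}*g_{i'})(\iota(x))$ involves $g_{i'}$ only on $[0,2\Gamma/3]$. So a bound of the same form holds for all $x$. For large $\Gamma$ this yields $K\le C|\omega|$. In particular, \eqref{system} with $\omega=0$ has only the zero solution. By Lemma~\ref{lem:fred}(i), $\Lambda$ is holomorphic on the disc \eqref{disc}.

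\emph{Step 4: The Lyapunov exponent.} Take $\omega=1$, so that $K\le C$ and $a_2=1/D+O(e^{-\eta\Gamma/3})$. Let
\[
\psi(x)=\E\,\frac{(e^{\xi_1}-1)e^{-x}}{1+(e^{\xi_1}-1)e^{-x}} .
\]
The integrand of $-\Psi'(x)$ equals that of $\psi(x)$ multiplied by a factor in $[0,1]$, and this factor is at least $1-e^{\xi_1-\Gamma}$. The two integrands thus differ by at most $\min(1,e^{\xi_1-x})\min(1,e^{\xi_1-\Gamma})$. Hence
\[
|\psi(x)|\le Ce^{-\gamma x},\qquad|\Psi'(x)+\psi(x)|\le Ce^{-\gamma(x+\Gamma)/2}.
\]
Inserting these bounds, \eqref{Psibounds}, and \eqref{close} into \eqref{LambdaPsi}, we obtain
\[
\Lambda=a_2F_0+O(e^{-\eta\Gamma}),\qquad F_0=\int_0^\infty\psi(x)\,(p_2*H_2)(x)\,dx .
\]
The function $F_0$ is holomorphic in $\alpha$ and real for real $\alpha$. At $\alpha=0$ it is positive, since $\psi>0$, $H_2\ge0$, and $H_2(x)\to\infty$. By \eqref{D}, the estimate \eqref{crossover} holds with $F=F_0/(1+\alpha c_2)$. \hfill$\blacksquare$

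\end{document}
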